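# Learning Decision Lists in an Infinite Attribute Space in Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

In many classification problems an example is a short list of attributes, such as words or diagnosis codes, drawn from a vocabulary that has no useful bound. Blum formalized this setting in 1990 as the infinite attribute model and asked whether decision lists can be learned efficiently in it. For lists of length $r$ and examples with at most $n$ attributes, the best known running time is $n^{\tilde O(r^{1/3})}$. We give an algorithm that learns such lists from random examples to error $\varepsilon$, under every distribution, in time $\exp\{O(\log^{10}(2nr/\varepsilon))\}$. The algorithm rests on a structural theorem. From the covariates alone one can construct quasi-polynomially many large sets such that every short list of equality tests is nearly constant on one of them. The same theorem shows that decision lists of equality queries have large, nearly monochromatic rectangles. Consequently, inner product on two $N$-bit strings requires such lists, and lists of exact threshold functions, to have length $2^{\Omega(N^{1/10})}$.

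## 1 Introduction

Decision lists are sequences of if-then clauses. Over a fixed set of attributes they can be learned by a simple greedy procedure (Rivest, 1987), but the number of examples it needs grows with the number of attributes. This is a serious limitation when each example mentions a few attributes out of an enormous vocabulary. The infinite attribute model (Blum, 1992) isolates this situation. An example is a set of at most $n$ attributes, the target depends on at most $r$ attributes, and the cost of learning may not depend on the size of the vocabulary.

Conjunctions and disjunctions are learnable in polynomial time in this model, and Blum asked whether decision lists are as well. The question motivated the study of attribute-efficient learning of decision lists (Blum et al., 1995; Valiant, 1999); see Klivans and Servedio (2006) for the history. The difficulty is computational, since polynomially many examples suffice if one may search over all short lists.

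Efficient algorithms are known for lists whose labels alternate a bounded number of times (Dhagat and Hellerstein, 1994; Nevo and El-Yaniv, 2002), and under distributional assumptions (Long and Servedio, 2006). For general lists, Klivans and Servedio (2006) represent the target as the sign of a polynomial of low degree and weight, and apply the Winnow algorithm of Littlestone (1988). This gives time $n^{\tilde O(r^{1/3})}$. Servedio et al. (2012) reduce the number of examples at the cost of more time. Lower bounds on degree and weight (Beigel, 1994; Servedio et al., 2012) limit this approach. When $n$ and $r$ are polynomially related, every published general bound that we know of is exponential in a power of $r$.

Here we give a quasi-polynomial algorithm. It applies to every distribution and every decision list, including lists with negated attributes. It does not answer Blum's question in full: the time is not polynomial, and the guarantee is for random examples rather than for the online mistake-bound model.

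A second contribution is a rectangle theorem for decision lists whose tests have the form $a(u)=b(v)$, with arbitrary functions $a$ and $b$. These include decision lists of exact threshold functions. Chattopadhyay and Mande (2018) showed that short lists of equalities can have large sign rank, which rules out the standard lower bound method, and they raised the problem of proving lower bounds for lists of exact thresholds. Podolskii and Prior (2026) study lists with bounded alternation and note that no strong lower bound is known for unrestricted lists of exact thresholds. The conditional bounds of Tomar (2026) concern linear combinations and modular sums of threshold gates, rather than lists. We obtain a lower bound of $2^{\Omega(N^{1/10})}$ with no restriction on weights, encodings or alternation.

Our proofs borrow several devices:

- Impagliazzo and Williams (2010) repeatedly delete small sets to analyze lists of rectangles.
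- Our use of profiles is in the spirit of the uniformization of Alon et al. (2007).
- Geometric random shifts come from graph decomposition (Linial and Saks, 1993; Miller et al., 2013).
- The binary-counter schedule is that of Bentley and Saxe (1980).

Section 2 describes the model and the algorithm. Section 3 states the results and outlines the main argument, and Section 4 discusses open problems. Complete proofs are in the Supplementary Materials.

## 2 Methodology

### 2.1 Framework

Let $\mathcal A$ be a linearly ordered set of attributes, for example the set of all finite strings. An example is a set $X\subset\mathcal A$ with $|X|\le n$. A decision list of length $r$ is a function $f$ of the form

$$
\texttt{if } t_1(X) \texttt{ then } c_1;\quad \texttt{else if } t_2(X) \texttt{ then } c_2;\quad\dots\quad \texttt{else if } t_r(X) \texttt{ then } c_r;\quad \texttt{else } c_{r+1}.
$$

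Each label $c_i$ is in $\{0,1\}$, and each test $t_i$ is either "$a\in X$" or "$a\notin X$" for some $a\in\mathcal A$.

We observe $(X_i,f(X_i))$, $i=1,\dots,M$, where the $X_i$ are independent draws from an unknown distribution. The learner is given $n,r\ge1$ and $\varepsilon,\rho\in(0,1)$. With probability at least $1-\rho$, it must return a classifier $\hat f$ satisfying $\Pr\{\hat f(X)\ne f(X)\}\le\varepsilon$. Our algorithm only copies and compares attributes, and we count each such operation as one step. Throughout, $\log$ denotes the logarithm to base two.

Most of the work concerns vectors $x=(x_1,\dots,x_d)$ of categorical covariates, each with arbitrarily many levels. An *equality list* on such vectors is a decision list whose clauses have the form "$x_p=a$" and whose last clause holds with probability one. A default label is expressed by a clause on a constant covariate.

**Remark 1.** A natural approach is to ignore attributes of frequency below some $\alpha$. This leaves up to $n/\alpha$ attributes and can corrupt a fraction $r\alpha$ of the labels. The greedy procedure may have to rely on a clause that covers only a fraction of order $\alpha/n$ of the data. The corruption can thus exceed the signal by a factor of order $nr$, however $\alpha$ is chosen. We instead construct sets on which the rare clauses of the target have little *relative* mass.

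### 2.2 Construction of Cells

Fix $d\ge2$, a bound $s\ge1$ on the number of clauses, and a tolerance $\eta\in(0,1/2)$. Define

$$
\begin{gathered}
\lambda=\lceil\log(8ds/\eta)\rceil,\qquad k=2\lambda^2,\qquad K=3\lambda^3,\qquad \delta=5\lambda^4,\\
\Gamma=3(\lambda+1)\delta,\qquad W=(\lambda+1)\Gamma,\qquad \ell=(\lambda+1)W,\qquad \gamma=2^{-2\delta-(\ell+2)K}.
\end{gathered}\tag{1}
$$

Thus $\lambda\ge6$ and $\log(1/\gamma)=O(\lambda^{10})$. The input to the construction is a finitely supported distribution of $d$ covariates. No labels are used.

#### 2.2.1 Grouping of rare levels

For each covariate, scan its levels of positive probability in increasing order, choosing any order if none is given. Add the next level to the current group if the resulting group has probability below $2^{-\ell}$. Otherwise, start a new group with that level.

Every group either is a single level or has probability below $2^{-\ell}$. Two consecutive groups have total probability at least $2^{-\ell}$, so there are at most $2^{\ell+2}$ groups. A level outside the support is assigned to the last group whose least member does not exceed it, or to the first group if there is no such group.

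Replace each level by the index of its group. This gives a distribution $\mu$ on $\Sigma^d$, where $|\Sigma|=2^{\ell+2}$. For $A\subseteq[d]=\{1,\dots,d\}$, write $x_A$ for the corresponding subvector and $\mu(x_A)$ for $\mu\{z:z_A=x_A\}$. Conditional probabilities are abbreviated in the same way.

#### 2.2.2 Profiles

For $P\subseteq[d]$ with $|P|\le\lambda$ and $q\in[d]$, define the pointwise mutual information

$$
i_x(q;P)=\log\frac{\mu(x_q\mid x_P)}{\mu(x_q)} .
$$

Draw independent $G_1,\dots,G_d$ with $\Pr(G_q=g)=2^{-g-1}$ for $g=0,1,\dots$, and set $\beta_q=(\lambda-G_q)W$. The *profile* $\tau_P(x)$ is the vector whose $q$th entry is

$$
\max\left\{0,\ \left\lceil\frac{i_x(q;P)-\beta_q}{\Gamma}\right\rceil\right\}.
$$

A profile is *low* if all its entries are at most $\lambda+1$, that is, if $i_x(q;P)\le\beta_q+W$ for all $q$. It is *sparse* if at most $k$ entries are nonzero.

#### 2.2.3 Trimming

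Let $\Omega_0$ be the set of $x\in\Sigma^d$ that satisfy the following conditions. The first ensures that the quantities in the other two are defined.

- **(C1)** $\mu(x_A)\ge2^{-\delta}|\Sigma|^{-K}$ whenever $|A|\le K$.
- **(C2)** $\mu(x_U\mid x_{P'})\ge2^{-\delta}\mu(x_U\mid x_P)$ whenever $P\subseteq P'$, $|P'|\le\lambda$ and $|U|\le\lambda k$.
- **(C3)** Whenever $|P|\le\lambda$ and $\tau_P(x)$ is low, it is also sparse.

A *block* is specified by sets $A,P\subseteq[d]$ with $|A|\le K$ and $|P|\le\lambda$, a vector $u\in\Sigma^A$, and a low, sparse profile $\tau$. It is the set

$$
B(A,P,u,\tau)=\{x\in\Omega_0:\ x_A=u,\ \tau_P(x)=\tau\}.
$$

Start with $\Omega=\Omega_0$. While some block $B=B(A,P,u,\tau)$ that has not yet been deleted satisfies

$$
\mu(B\cap\Omega)<2^{-\delta}\mu\{z:z_A=u\},
$$

delete it by replacing $\Omega$ with $\Omega\setminus B$. Call the final set $\Omega^*$. Accept the result if $\max_qG_q\le\lambda$ and $\mu(\Omega^*)\ge1/2$. Otherwise draw new $G_q$ and repeat.

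The *cells* are the nonempty sets $B\cap\Omega^*$. We identify a cell with its preimage under the grouping map.

Suppose $w\in\Omega^*$ and $\tau_P(w)$ is low. By (C3), $B(A,P,w_A,\tau_P(w))$ is a block, and we write $C(w;A,P)$ for its cell. The block contains $w$, so it was never deleted. Therefore, using (C1),

$$
\mu\{C(w;A,P)\}\ \ge\ 2^{-\delta}\mu(w_A)\ \ge\ \gamma. \tag{2}
$$

**Proposition 1.** *Each attempt is accepted with probability at least $1/2$. There are at most $1/\gamma$ blocks, and every cell has probability at least $\gamma$. For the empirical distribution of at most $M$ vectors, the construction takes expected time polynomial in $M$ and $1/\gamma$.*

### 2.3 Construction of the Classifier

Take $d=3n$, $s=nr+1$ and $\eta=\varepsilon/4$ in (1).

Given a nonempty set $R$ of sample indices, let $\mathcal F_R$ be the set of attributes present in more than half of the examples indexed by $R$. Then $|\mathcal F_R|<2n$. Encode an example $X$ by $d$ covariates as follows:

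- The first $n$ list the attributes of $X$ in increasing order, padded with a blank symbol that is ordered below all attributes.
- The next $|\mathcal F_R|$ are the indicators of $a\in X$ for $a\in\mathcal F_R$.
- The remaining covariates, of which there is at least one, are constant.

The classifier is a list of cells, built one clause at a time.

**Step 1.** Set $R=\{1,\dots,M\}$ and start with an empty list.

**Step 2.** Let $a^*$ range over the attributes outside $\mathcal F_R$ that occur in the examples indexed by $R$, together with a dummy attribute that occurs in no example. For each $a^*$, put $R'=\{i\in R:a^*\notin X_i\}$. Apply Section 2.2 to the empirical distribution of the encodings of $X_i$, $i\in R'$.

**Step 3.** Find $a^*$, a cell $C$ constructed for it, and a label $c$ shared by at least a fraction $1-\eta$ of the examples of $R'$ in $C$. Append the clause "if $a^*\notin X$ and the encoding of $X$ is in $C$, then $c$." Remove from $R$ the examples that satisfy this clause.

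**Step 4.** If $|R|>\varepsilon M/4$, return to Step 2. Otherwise append the default label $0$ and output the list $\hat f$.

## 3 Theoretical Results

The first theorem guarantees that Step 3 can always be carried out. Its bounds do not involve the numbers of levels of the covariates.

**Theorem 1.** *Consider any finitely supported distribution of $d$ covariates and any accepted outcome of the construction in Section 2.2. For every equality list with at most $s$ clauses, there are a cell $C$ and a clause $v$ such that*

$$
\Pr(v\text{ is the first clause that holds}\mid C)\ge1-\eta .
$$

The proof moves from cell to cell. Each cell lies inside a clause of the list. If it also contains a typical point that satisfies an earlier clause, we move to a cell inside that clause, so there are at most $s$ moves. We cannot retain the constraints of all previous cells, because the mass could fall exponentially in $s$. If we retain none, the sequence can drift into a rare clause.

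We monitor this drift through the information that the retained clauses carry about each covariate. When the information about covariate $q$ passes $\beta_q$, we hold the value of that covariate fixed. The random shifts ensure that at most $k$ covariates need this treatment at any move. Constraints are released on the schedule of a binary counter. As a result, only $\lambda$ groups of constraints are in force at once, and a covariate that stays above $\beta_q$ is released at most $\lambda$ times. Each release costs at most $\Gamma$ bits, so the information never exceeds $\beta_q+W$. Entering a rare clause would require more than this.

Combining Theorem 1 with a sample compression argument gives our main result.

**Theorem 2.** *There is an absolute constant $c_0$ such that the following holds. For a suitable sample size*

$$
M\le\exp\{c_0\log^{10}(2nr/\varepsilon)\}\,\log(2/\rho),
$$

*for every decision list $f$ of length at most $r$, and for every distribution on examples with at most $n$ attributes, the algorithm of Section 2.3 returns, with probability at least $1-\rho$, a classifier satisfying*

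$$
\Pr\{\hat f(X)\ne f(X)\}\le\varepsilon .
$$

*The expected running time and the time to evaluate $\hat f$ are polynomial in $M$.*

Theorem 2 also covers lists whose tests are conjunctions of at most $j$ present attributes. One treats every set of at most $j$ attributes as a new attribute, which replaces $n$ by $(n+1)^j$.

Because the cells do not depend on the list, many different lists must share a cell. This gives the following consequence for communication complexity.

**Theorem 3.** *Let $\mathcal U,\mathcal V$ be finite sets. Suppose that $F:\mathcal U\times\mathcal V\to\{0,1\}$ is computed by a decision list with $r\ge1$ tests of the form $a_i(u)=b_i(v)$, where $a_i$ and $b_i$ are arbitrary functions.*

*(i) For every product distribution on $\mathcal U\times\mathcal V$ and every $\eta\in(0,1/2)$, there is a rectangle $\mathcal U'\times\mathcal V'$ of probability at least $\exp\{-O(\log^{10}(r/\eta))\}$ on which $F$ takes one value with conditional probability at least $1-\eta$.*

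*(ii) If $F(u,v)=\sum_{j=1}^N u_jv_j \bmod 2$ on $\{0,1\}^N\times\{0,1\}^N$, then $r\ge2^{\Omega(N^{1/10})}$. In particular, this bound holds for decision lists whose tests are linear equations in $(u,v)$ with arbitrary real coefficients.*

## 4 Discussion

Decision lists over an unbounded vocabulary can be learned from random examples in quasi-polynomial time. The method avoids the lower bounds for polynomial representations because its cells adapt to the distribution and each cell needs to describe the target only locally. We have not tried to optimize the exponent $10$, and the constants in (1) are far too large for practical use.

Three questions remain. The first is whether polynomial time is possible. The second is whether a comparable mistake bound can be achieved online, where there is no fixed distribution to trim. The third concerns dense examples. Our sample size is independent of the vocabulary but is quasi-polynomial in the number $n$ of attributes present, whereas attribute efficiency in the usual sense asks for polylogarithmic dependence on $n$.

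## References

Alon, N., Newman, I., Shen, A., Tardos, G., and Vereshchagin, N. (2007). Partitioning multi-dimensional sets in a small number of "uniform" parts. *European Journal of Combinatorics* 28.

Beigel, R. (1994). Perceptrons, PP, and the polynomial hierarchy. *Computational Complexity* 4.

Bentley, J. L. and Saxe, J. B. (1980). Decomposable searching problems I: Static-to-dynamic transformation. *Journal of Algorithms* 1.

Blum, A. (1992). Learning Boolean functions in an infinite attribute space. *Machine Learning* 9. Preliminary version in *STOC* 1990.

Blum, A., Hellerstein, L., and Littlestone, N. (1995). Learning in the presence of finitely or infinitely many irrelevant attributes. *Journal of Computer and System Sciences* 50.

Chattopadhyay, A. and Mande, N. S. (2018). A short list of equalities induces large sign rank. *FOCS*.

Dhagat, A. and Hellerstein, L. (1994). PAC learning with irrelevant attributes. *FOCS*.

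Impagliazzo, R. and Williams, R. (2010). Communication complexity with synchronized clocks. *CCC*.

Klivans, A. R. and Servedio, R. A. (2006). Toward attribute efficient learning of decision lists and parities. *Journal of Machine Learning Research* 7.

Linial, N. and Saks, M. (1993). Low diameter graph decompositions. *Combinatorica* 13.

Littlestone, N. (1988). Learning quickly when irrelevant attributes abound: A new linear-threshold algorithm. *Machine Learning* 2.

Littlestone, N. and Warmuth, M. K. (1986). Relating data compression and learnability. Technical report, University of California, Santa Cruz.

Long, P. M. and Servedio, R. A. (2006). Attribute-efficient learning of decision lists and linear threshold functions under unconcentrated distributions. *NIPS*.

Miller, G. L., Peng, R., and Xu, S. C. (2013). Parallel graph decompositions using random shifts. *SPAA*.

Nevo, Z. and El-Yaniv, R. (2002). On online learning of decision lists. *Journal of Machine Learning Research* 3.

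Podolskii, V. and Prior, M. (2026). Alternation depth of threshold decision lists. *ICALP*. Also ECCC TR25-143.

Rivest, R. L. (1987). Learning decision lists. *Machine Learning* 2.

Servedio, R. A., Tan, L.-Y., and Thaler, J. (2012). Attribute-efficient learning and weight-degree tradeoffs for polynomial threshold functions. *COLT*.

Tomar, T. S. (2026). Lower bounds for inner product and Kronecker powers: composite moduli, threshold gates, and linear circuits of every depth. arXiv:2612.00720.

Valiant, L. G. (1999). Projection learning. *Machine Learning* 37.

---

# Supplementary Materials

## A Proofs

### A.1 Notation and counting

By (1), we have $d\le2^{\lambda-4}$, $s+1\le2^\lambda$, $2^{-\delta}\le\eta$ and $\lambda k+\lambda\le K$.

The set $[d]$ has at most $(d+1)^j\le2^{\lambda j}$ subsets of size at most $j$. The number of low, sparse profiles is at most $\{d(\lambda+1)+1\}^k\le2^{4\lambda^3}$. Since $\lambda\ge6$, the number of triples $(A,P,\tau)$ that occur in the specification of a block is at most

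$$
2^{3\lambda^4+\lambda^2+4\lambda^3}\le2^{4\lambda^4}. \tag{3}
$$

The number of sets $A$ in (C1) and the number of triples $(U,P,P')$ in (C2) are also each at most $2^{4\lambda^4}$.

### A.2 Proof of Proposition 1

**Lemma 1.** *Fix $x$ in the support of $\mu$ and $P$ with $|P|\le\lambda$. The probability over $G_1,\dots,G_d$ that $\tau_P(x)$ is low but not sparse is at most $2^{-k}$.*

*Proof.* Put $g_q=\lfloor\lambda+1-i_x(q;P)/W\rfloor$. The profile is low exactly when $G_q\le g_q$ for all $q$. Its $q$th entry is nonzero exactly when $G_q\ge g_q$.

If some $g_q$ is negative, the profile is never low. Otherwise, condition on the set $Q=\{q:G_q\ge g_q\}$. The events $\{G_q=g_q\}$, $q\in Q$, are then independent, and each has probability $1/2$. So the profile is low with conditional probability $2^{-|Q|}$. It fails to be sparse only if $|Q|>k$. ∎

We now bound the mass lost in each part of the construction.

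*Condition (C1).* For a fixed $A$ there are at most $|\Sigma|^K$ values of $x_A$. Hence the points that violate (C1) for this $A$ have mass at most $2^{-\delta}$.

*Condition (C2).* Fix $(U,P,P')$ and condition on $x_{P'}$, which determines $x_P$. The violating values of $x_U$ have conditional mass at most $2^{-\delta}\sum_{x_U}\mu(x_U\mid x_P)=2^{-\delta}$.

*Deletions.* A block is deleted at most once, and its deletion removes mass less than $2^{-\delta}\mu\{z:z_A=u\}$. Summing over $u$ gives at most $2^{-\delta}$ for each $(A,P,\tau)$.

By Section A.1, these three losses total at most $3\cdot2^{4\lambda^4-\delta}<1/4$.

*Condition (C3).* By Lemma 1, the points that violate (C3) have expected mass at most $2^{\lambda^2-k}=2^{-\lambda^2}$. By Markov's inequality, their mass exceeds $1/4$ with probability at most $2^{2-\lambda^2}$.

In addition, $\Pr(\max_qG_q>\lambda)\le d\,2^{-\lambda-1}\le1/32$. An attempt is therefore accepted with probability at least $1/2$.

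By (3), there are at most $2^{4\lambda^4}|\Sigma|^K\le1/\gamma$ blocks. Every cell has the form $C(w;A,P)$, so (2) gives the lower bound on its probability.

For an empirical distribution, tabulate the number of observations with $x_A=u$ for all $|A|\le K$ and all $u$. The table has at most $1/\gamma$ entries. Given the table and the $G_q$, conditions (C1)–(C3) and all profiles of any $x\in\Sigma^d$ are determined by comparing ratios of products of counts with powers of two. There are at most $1/\gamma$ deletions, and each is found by scanning the blocks and the observations. Thus an attempt takes time polynomial in $M$ and $1/\gamma$. ∎

### A.3 Information carried by the clauses

In Sections A.3 and A.4, fix an accepted construction and an equality list on $\Sigma^d$. Its clauses are $x_{p_v}=a_v$, indexed by $v=1,2,\dots$, and there are at most $s$ of them. All sets are tacitly intersected with the support of $\mu$. Write $\operatorname{first}(x)$ for the index of the first clause that $x$ satisfies. Call a clause *rare* if it holds with probability below $2^{-\ell}$.

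A *pattern* is a set $T$ of at most $\lambda$ clauses such that the set $E_T$ of points satisfying all of them is nonempty. The empty set is a pattern, and there are at most $2^{\lambda^2}$ patterns. Put $P_T=\{p_v:v\in T\}$. For every $x\in E_T$ we have $E_T=\{z:z_{P_T}=x_{P_T}\}$.

Define

$$
\varphi_q(x)=\log\ \max_T\frac{\mu(x_q\mid E_T)}{\mu(x_q)},
$$

where the maximum is over all patterns. This quantity depends on $x$ only through $x_q$, and

$$
i_x(q;P_T)\le\varphi_q(x)\qquad\text{for all }x\in E_T. \tag{4}
$$

Call $x$ *regular* if $\varphi_q(x)\le\beta_q+W$ for all $q$.

**Lemma 2.** *A regular point satisfies no rare clause.*

*Proof.* Suppose $x$ satisfies a rare clause $v$. The pattern $\{v\}$ gives $\varphi_{p_v}(x)\ge-\log\mu(E_{\{v\}})>\ell\ge\beta_{p_v}+W$. ∎

The next lemma shows that (4) is nearly an equality on most of $E_T$, even after further covariates are fixed at suitable values. Let

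$$
D_T=\{x\in E_T:\ \varphi_q(x)>i_x(q;P_T)+\Gamma\text{ for some }q\}.
$$

For a measure $\nu$, write $\nu(x_U)=\nu\{z:z_U=x_U\}$.

**Lemma 3.** *There is a measure $\nu$ of total mass at most one with the following property. If $T$ is a pattern, $x\in E_T$, $U\subseteq[d]$ and*

$$
\nu(x_U)\le2^{3\lambda\delta}\mu(x_U\mid E_T),
$$

*then $\mu(D_T\mid x_{P_T\cup U})\le2^{-2\delta}$.*

*Proof.* If $z\in D_T$, there are a covariate $q$ and a pattern $T'$ with $\mu(z_q\mid E_T)<2^{-\Gamma}\mu(z_q\mid E_{T'})$. For fixed $q$ and $T'$, the values $z_q$ with this property have total probability at most $2^{-\Gamma}$ given $E_T$. Hence $\mu(D_T\mid E_T)\le d\,2^{\lambda^2-\Gamma}$.

Define

$$
\nu(\,\cdot\,)=2^{\Gamma-\delta}\sum_T\mu(\,\cdot\,\cap D_T\mid E_T).
$$

Its total mass is at most $d\,2^{2\lambda^2-\delta}\le1$. Keeping only the term for $T$ gives

$$
\nu(x_U)\ge2^{\Gamma-\delta}\,\mu(D_T\mid x_{P_T\cup U})\,\mu(x_U\mid E_T).
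$$

Under the hypothesis, it follows that $\mu(D_T\mid x_{P_T\cup U})\le2^{3\lambda\delta+\delta-\Gamma}=2^{-2\delta}$. ∎

### A.4 Moving to an earlier clause

Let $t\ge0$ have binary expansion $t=2^{j_1}+\dots+2^{j_m}$, where $j_1>\dots>j_m$, and $m=0$ if $t=0$. A *state at time $t$* consists of:

- a point $w\in\Omega^*$;
- clauses $v_1,\dots,v_m$, all satisfied by $w$;
- disjoint sets $S_1,\dots,S_m\subseteq[d]$, each of size at most $k$.

Put $T_e=\{v_1,\dots,v_e\}$ and $U_e=S_1\cup\dots\cup S_e$, with $T_0=U_0=\emptyset$. A state must satisfy the following conditions.

- **(I1)** $\nu(w_{U_e})\le2^{3e\delta}\mu(w_{U_e}\mid E_{T_e})$ for $0\le e\le m$.
- **(I2)** $\varphi_q(w)\le\beta_q+(j_e+2)\Gamma$ for $q\in S_e$ and $1\le e\le m$.
- **(I3)** $\varphi_q(w)\le\beta_q+\Gamma$ for $q\notin U_m$.
- **(I4)** $\operatorname{first}(w)\le s-t$.

We only consider times $t\le s<2^\lambda$. For these, $m\le\lambda$ and every $j_e\le\lambda-1$. Thus each $T_e$ is a pattern. Since $W=(\lambda+1)\Gamma$, conditions (I2) and (I3) imply that $w$ is regular.

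**Lemma 4.** *Suppose that there is a state at time $t$. Then at least one of the following holds.*

*(a) There is a state at time $t+1$.*

*(b) There are a cell $C$ and a clause $v$ such that the regular points $x\in C$ with $\operatorname{first}(x)=v$ carry at least a fraction $1-2^{-\delta}$ of the mass of $C$.*

*Proof.* By (I4), $t+1\le s$. Write

$$
t+1=2^{j_1}+\dots+2^{j_h}+2^j,\qquad j_1>\dots>j_h>j .
$$

The first $h$ exponents are those of $t$, and $j_e\le j-1$ for $h<e\le m$. Also $h+1\le\lambda$. We retain $(v_e,S_e)$ for $e\le h$ and discard the others. Put

$$
v=\operatorname{first}(w),\qquad T=T_h\cup\{v\},\qquad P=P_T,\qquad U=U_h,\qquad \tau=\tau_P(w).
$$

*Choice of the covariates to fix.* The point $w$ is regular and lies in $E_T$. By (4), $\tau$ is low, and by (C3) it is sparse. Let

$$
S=\{q\notin U:\tau_q>0\},\qquad U'=U\cup S .
$$

Then $|S|\le k$ and $|P\cup U'|\le K$.

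A covariate $q\notin U$ belongs either to some $S_e$ with $j_e\le j-1$ or to none of the $S_e$. In both cases, (I2) and (I3) give $\varphi_q(w)\le\beta_q+(j+1)\Gamma$. By (4),

$$
\tau_q\le j+1\qquad\text{for all }q\notin U. \tag{5}
$$

*Choice of their values.* Apply (I1) with $e=h$, and then (C2) with $P_{T_h}\subseteq P$. This gives

$$
\nu(w_U)\le2^{3h\delta}\mu(w_U\mid E_{T_h})\le2^{(3h+1)\delta}\mu(w_U\mid E_T). \tag{6}
$$

Let $H=\{z:z_{P\cup U}=w_{P\cup U}\}=E_T\cap\{z:z_U=w_U\}$, and let

$$
Z=\{x\in H:\ \nu(x_{U'})>2^{2\delta}\,\nu(w_U)\,\mu(x_{U'}\mid H)\}.
$$

We claim that $\mu(Z\mid H)\le2^{-2\delta}$. If $\nu(w_U)=0$, then $Z$ is empty. Otherwise, sum the defining inequality over the distinct values of $x_{U'}$ that occur in $Z$. These values all extend $w_U$, so their $\nu$-masses total at most $\nu(w_U)$. The claim follows.

By (2), the cell $C(w;P\cup U,P)$ has conditional probability at least $2^{-\delta}$ given $H$. It therefore contains a point $y\notin Z$. Using (6),

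$$
\nu(y_{U'})\le2^{(3h+3)\delta}\,\mu(w_U\mid E_T)\,\mu(y_{U'}\mid H)=2^{3(h+1)\delta}\mu(y_{U'}\mid E_T). \tag{7}
$$

*The new cell.* We have $y\in\Omega^*\cap E_T$ and $\tau_P(y)=\tau$. Let $C=C(y;P\cup U',P)$, which is contained in $E_T$. By (7) and $h+1\le\lambda$, Lemma 3 applies to $T$, $y$ and $U'$. Together with (2), it gives

$$
\mu(C\cap D_T)\le2^{-2\delta}\mu(y_{P\cup U'})\le2^{-\delta}\mu(C). \tag{8}
$$

Take any $x\in C\setminus D_T$. It lies in $\Omega^*$ and satisfies $v_1,\dots,v_h,v$. We check that $x$, with these clauses and the sets $S_1,\dots,S_h,S$, satisfies (I1)–(I3) at time $t+1$.

Since $x_U=w_U$ and $\varphi_q$ depends only on covariate $q$, conditions (I1) and (I2) for $e\le h$ are inherited from $w$. Since $x_{U'}=y_{U'}$, condition (I1) for $e=h+1$ is (7). Finally, $x\notin D_T$ and $\tau_P(x)=\tau$, so for every $q$,

$$
\varphi_q(x)\le i_x(q;P)+\Gamma\le\beta_q+(\tau_q+1)\Gamma .
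$$

For $q\in S$, this inequality and (5) give (I2) with exponent $j$. For $q\notin U'$ we have $\tau_q=0$, which gives (I3). In particular, every $x\in C\setminus D_T$ is regular.

Every such $x$ satisfies clause $v$, so $\operatorname{first}(x)\le v\le s-t$. If one of them has $\operatorname{first}(x)<v$, it also satisfies (I4) at time $t+1$, and (a) holds. Otherwise $\operatorname{first}(x)=v$ throughout $C\setminus D_T$, and (8) gives (b). ∎

### A.5 Proof of Theorem 1

Delete from the given list all clauses of probability zero. Replace each remaining clause "$x_p=a$" by "$x_p$ lies in the group of $a$." The result is an equality list on $\Sigma^d$, to which Sections A.3 and A.4 apply.

Lemma 3 with $T=U=\emptyset$ gives $\mu(D_\emptyset)\le2^{-2\delta}<\mu(\Omega^*)$. Choose $w\in\Omega^*\setminus D_\emptyset$. Since $i_w(q;\emptyset)=0$ and $\beta_q\ge0$, we have $\varphi_q(w)\le\Gamma\le\beta_q+\Gamma$ for all $q$. Conditions (I1), (I2) and (I4) are immediate for $t=0$, so $w$ is a state at time $0$.

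By (I4), there is no state at time $s$. Hence alternative (b) of Lemma 4 holds at some time, for a cell $C$ and a clause $v$.

Now consider a vector in the support of the original distribution whose grouped image is regular. If it satisfies an original clause, it satisfies the corresponding grouped clause. Conversely, by Lemma 2, any grouped clause that it satisfies has probability at least $2^{-\ell}$. That group is therefore a single level, and the original clause holds. The vector thus satisfies the same clauses in both lists. So $v$ is the first clause of the original list to hold on at least a fraction $1-2^{-\delta}\ge1-\eta$ of the mass of $C$. ∎

### A.6 Proof of Theorem 2

Let $J=\gamma^{-3}$, and let $M$ be the least positive integer with

$$
M\ge6\varepsilon^{-2}\{J\ln(M+1)+\ln(1/\rho)\}. \tag{9}
$$

Then $M\ge4J$ and $M=O[\varepsilon^{-2}\{J\log(J/\varepsilon)+\log(1/\rho)\}]$. Since $\lambda=O\{\log(2nr/\varepsilon)\}$, this is within the stated bound.

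*Step 3 always succeeds.* Fix the current $R$. Consider the first test of $f$ of the form "$a\notin X$" with $a\notin\mathcal F_R$. If this test exists and $a$ occurs in an example indexed by $R$, take $a^*=a$. Otherwise take the dummy attribute. If the test exists, it holds throughout $R'$, so on $R'$ we can truncate $f$ there and use the label of that test as the default.

In the truncated list, a test "$a\in X$" is equivalent to $n$ consecutive equality clauses with the same label, one for each position. Every remaining test "$a\notin X$" has $a\in\mathcal F_R$, so it is a single equality clause on an indicator. The default is a clause on a constant covariate. Hence $f$ agrees on $R'$ with an equality list of at most $nr+1=s$ clauses. Theorem 1 supplies the required cell and label.

*Training error and time.* Every choice of $a^*$ has $|R'|\ge|R|/2$. Each round therefore removes at least a fraction $\gamma/2$ of $R$, and the number of rounds is at most

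$$
(2/\gamma)\ln(4/\varepsilon)+1\le3\lambda/\gamma .
$$

A round tries at most $nM+1$ values of $a^*$. By Proposition 1, the expected total time is polynomial in $M$.

Each clause mislabels at most a fraction $\eta=\varepsilon/4$ of the examples it removes, and at most $\varepsilon M/4$ examples reach the default. So $\hat f$ makes at most $\varepsilon M/2$ errors on the sample.

*Description of the classifier.* One clause of $\hat f$ is determined by:

- $a^*$, the set $\mathcal F_R$, and the least members of the groups, which together are at most $1+2n+d\,2^{\ell+2}$ symbols;
- the integers $G_1,\dots,G_d$;
- the table of at most $1/\gamma$ counts from Section A.2;
- one bit for each block, recording whether it was deleted;
- the index of the chosen block and the label.

These data allow the clause to be evaluated on any example in time polynomial in $M$.

Each symbol in the first item is either a fixed special symbol or an attribute from the sample. In the latter case it can be named by the index of an example and a position within it. A clause is thus described by at most $4/\gamma$ integers from $\{0,\dots,M\}$. The whole list is described by at most $12\lambda/\gamma^2+1\le J$ such integers.

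*Generalization.* We use the compression argument of Littlestone and Warmuth (1986). Fix a string in $\{0,\dots,M\}^J$. It names at most $J$ sample indices and determines a classifier that depends on the sample only through the named examples. A string that is not a valid description is taken to determine the constant $0$.

Condition on the named examples. The other examples are independent draws, and there are $M'\ge3M/4$ of them. If the classifier makes at most $\varepsilon M/2$ errors on the sample, its error rate on these $M'$ examples is at most $2\varepsilon/3$. If its true error exceeds $\varepsilon$, Hoeffding's inequality bounds the probability of this event by

$$
\exp\{-2M'(\varepsilon/3)^2\}\le\exp(-M\varepsilon^2/6).
$$

A union bound over all strings shows that $\hat f$ has true error above $\varepsilon$ with probability at most $(M+1)^J\exp(-M\varepsilon^2/6)$. By (9), this is at most $\rho$. ∎

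### A.7 Proof of Theorem 3

(i) Associate with $v\in\mathcal V$ the covariates $b_1(v),\dots,b_r(v)$ and one constant covariate. Fix an accepted construction for their distribution, with $d=s=r+1$.

For each $u$, the function $F(u,\cdot)$ is an equality list in these covariates. By Theorem 1, there are a cell $C_u$ and a label $c_u$ such that $F(u,\cdot)=c_u$ on at least a fraction $1-\eta$ of the mass of $C_u$.

There are at most $2/\gamma$ possible pairs $(C_u,c_u)$. One pair $(C,c)$ is therefore shared by a set $\mathcal U'$ of probability at least $\gamma/2$. Let $\mathcal V'$ be the set of $v$ whose covariates lie in $C$. The rectangle $\mathcal U'\times\mathcal V'$ has probability at least $\gamma^2/2=\exp\{-O(\log^{10}(r/\eta))\}$. On it, $F=c$ with conditional probability at least $1-\eta$.

(ii) Apply (i) with the uniform distribution and $\eta=1/4$. The matrix with entries $(-1)^{F(u,v)}$ has orthogonal rows of length $2^{N/2}$, so its spectral norm is $2^{N/2}$. As in Lindsey's lemma, this gives

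$$
\tfrac12|\mathcal U'||\mathcal V'|\le\Big|\sum_{u\in\mathcal U',\,v\in\mathcal V'}(-1)^{F(u,v)}\Big|\le\big(2^N|\mathcal U'||\mathcal V'|\big)^{1/2}.
$$

The rectangle therefore has probability at most $2^{2-N}$. Comparison with (i) yields $N=O\{\log^{10}(4r)\}$, which is the stated bound.

Finally, a linear equation $\sum_j\alpha_ju_j+\sum_j\alpha'_jv_j=\theta$ is the test $a(u)=b(v)$ with $a(u)=\sum_j\alpha_ju_j$ and $b(v)=\theta-\sum_j\alpha'_jv_j$. ∎
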